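# Robust Clustering of Exponential Family Mixtures at the Optimal Separation in Polynomial Time

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bregman clustering is designed for mixtures of distributions from an exponential family. Its trimmed version resists outliers, but the guarantees concern a global minimizer that is hard to compute. We show that the underlying clustering problem can be solved in polynomial time. Consider a mixture of $d$-dimensional Poisson distributions with arbitrary intensities and weights at least $\alpha$. Suppose that the components are at Bhattacharyya distance at least $C\log(1/\alpha)$ from one another, and that a fraction $\alpha^C$ of the distribution is arbitrary. We recover the number of components, their means and the partition in time polynomial in $d$ and $1/\alpha$. The separation is optimal up to the constant, and neither condition involves the dimension or the size of the intensities. The clustering guarantee extends to multinomial, Gamma, negative binomial, Gaussian and many-trial binomial mixtures. At polynomial separation, the Poisson procedure tolerates contamination of the optimal order $\alpha$.

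## 1 Introduction

In model-based clustering, each observation comes from one of $k$ unknown distributions, and the task is to tell which. When these distributions belong to an exponential family, the natural measure of proximity is a Bregman divergence [1]. The squared Euclidean distance corresponds to Gaussian components. Word counts call for the Poisson divergence, and rainfall for the Gamma divergence.

Real data also contain outliers. Brécheteau, Fischer and Levrard [5] extended trimmed $k$-means [9] to Bregman divergences, and bounded the excess distortion and the breakdown point of the optimal trimmed codebook. Their algorithm only reaches a local minimum, and $k$ and the trimming level are selected by a heuristic. They suggest that clusterability assumptions could give further guarantees. The weakest such assumption is that the components overlap little. If all weights are at least $\alpha$, even a classifier that knows the components needs, in general, Bhattacharyya distances of order $\log(1/\alpha)$. We ask whether this separation suffices for a polynomial-time algorithm that sees only contaminated data.

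Most work on this question concerns spherical Gaussians. Higher-moment methods reach the optimal separation with outliers in quasi-polynomial time [13, 16, 19]. Without outliers, Li and Liu [20] come arbitrarily close to it in polynomial time, by storing high moments implicitly. Diakonikolas and Kane [11] reach it when all distances between means are comparable, and [14] gives polynomial-time density estimation. Li and Liu also treat translates of one Poincaré distribution from which samples are available.

Less is known for other families. Spectral methods need a separation polynomial in $k$, or non-degeneracy conditions on the means [8, 21]. Bregman Lloyd iterations attain the optimal error exponent, but under curvature conditions and from a good initial partition [15]. The obstacle is that no single Euclidean geometry fits the data. If counts are standardized by the mean of the mixture, a component may still have variance $1/\alpha$, and a moment of order $t$ pays this factor $t$ times. Taking square roots bounds the variances, but loses most of the signal carried by intensities far below one. For short texts over a large vocabulary, all intensities are of this kind.

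Section 2 introduces the model and the test on which our method rests. This test compares two observations with a random reshuffling of their counts. Its second moment is nearly one under *every* reshuffled pair of components, whatever their variances.

The results are stated in Section 3. We answer the question positively for all Poisson mixtures, with a contamination level that is polynomial in $\alpha$ and free of the dimension. To our knowledge, no earlier polynomial-time method has such a guarantee. The other families used in [5] reduce to the Poisson case.

Section 4 describes the algorithm. It builds a product of many small tests, one factor at a time, and compresses and trims it after each factor. Comparing pairs of observations and compressing recursively are ideas of [20, 11], related to spectral learning of hidden Markov models [17] and multi-view clustering [7]. Those tensor methods preserve the powers of the means in a fixed Euclidean norm. Here the norm is re-estimated at every step, and only a signal-to-noise ratio is preserved. Our constants are very large, and we make no claim of practical efficiency.

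Proofs are given in Sections 5 and 6, and technical proofs in Section 7.

## 2 Clustering with Bregman separation

### 2.1 Bregman divergences and separation

Let $(P_\mu)$ be a regular exponential family indexed by its mean, with densities $p_\mu$. Its Bregman divergence is $d_\phi(\mu,\mu')=\mathrm{KL}(P_\mu\|P_{\mu'})$ [1]. We measure separation by the Bhattacharyya distance
$$\delta(\mu,\mu')=-\log\int\sqrt{p_\mu p_{\mu'}}=\tfrac12\min_c\,[d_\phi(c,\mu)+d_\phi(c,\mu')].$$
For $\lambda\in\mathbb R_+^d$, let $\mathrm{Poi}(\lambda)$ be the law of independent Poisson variables with means $\lambda_j$. In this family $\delta=H^2/2$, where $H(\lambda,\lambda')=\|\sqrt\lambda-\sqrt{\lambda'}\|$. Operations and inequalities on vectors are coordinatewise, and $0/0=0$.

Assignment to the nearest codepoint in Bregman divergence is unstable when some intensities are close to zero. We use instead a robust test in the style of Birgé [3] and Baraud [2]. Say that $x$ *prefers* $\nu$ to $\nu'$ if
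$$\sum_j\frac{\sqrt{\nu_j}-\sqrt{\nu'_j}}{\sqrt{\nu_j}+\sqrt{\nu'_j}}\Big(x_j-\frac{\nu_j+\nu'_j}2\Big)>0 .$$

**Lemma 1.** *If $H(\lambda,\nu)\le H(\nu,\nu')/10$, then $X\sim\mathrm{Poi}(\lambda)$ prefers $\nu$ to $\nu'$ with probability at least $1-e^{-H^2(\nu,\nu')/40}$.*

### 2.2 Contaminated mixtures

Let $\Pi=\sum_{a=1}^kw_a\mathrm{Poi}(\lambda_a)$, with $w_a\ge\alpha$ and $\alpha\le1/2$. We observe independent draws from an arbitrary law $\Pi'$ with $\mathrm{TV}(\Pi,\Pi')\le\varepsilon$. The algorithm knows $\alpha$ but not $k$. This model includes Huber contamination. On a finite sample space, its guarantees transfer to an adversary who inspects the sample before altering it, by subsampling a polynomially larger sample [4].

Running times may depend polynomially on the bit length of the counts. Linear algebra, linear programming and draws from standard distributions are treated as exact. The letters $C,c$ denote positive universal constants.

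### 2.3 Splitting and shuffling

Regard a count vector $X$ as a bag containing $X_j$ tokens of type $j$, and give each token an independent uniform time in $[0,1]$. If $X\sim\mathrm{Poi}(\lambda)$, disjoint time intervals of length $s$ carry independent $\mathrm{Poi}(s\lambda)$ counts (see, e.g., [22]).

Now take two observations $X,Y$, from components $a,b$. We call $p=(a,b)$ the *class* of the pair; its weight is $w_p=w_aw_b\ge\alpha^2$. Give the sign $+$ to the tokens of $X$ and the sign $-$ to those of $Y$. Let $P_p$ be the law of the signed tokens, and $Q_p$ their law after *shuffling*, that is, after redrawing all signs uniformly. Put
$$\sigma_p=\frac{\lambda_a+\lambda_b}2,\qquad v=\frac{\lambda_a-\lambda_b}{\lambda_a+\lambda_b},\qquad \Delta_p=\sum_j\sigma_{p,j}v_j^2 .$$
Then $H^2(\lambda_a,\lambda_b)/2\le\Delta_p\le H^2(\lambda_a,\lambda_b)$. Under $Q_p$, the counts $N^+$ and $N^-$ in an interval of length $s$ are independent with law $\mathrm{Poi}(s\sigma_p)$. In particular $P_p=Q_p$ if $a=b$. On this interval the likelihood ratio is $\ell=\prod_j(1+v_j)^{N_j^+}(1-v_j)^{N_j^-}$, so that
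$$\mathbb E_{Q_p}\ell^4=\exp\Big(s\sum_j\sigma_{p,j}(12v_j^2+2v_j^4)\Big)\le e^{14s\Delta_p}.\tag{1}$$

**Lemma 2.** *Fix a class $p$, with vector $v$. On an interval of length $h$, let*
$$g=1+\sum_j\big[(\sqrt{1+v_j}-1)N_j^++(\sqrt{1-v_j}-1)N_j^-\big].$$
*Then $\mathbb E_{P_p}g\ge1+\frac34h\Delta_p$. Moreover, for every class $q$,*
$$\mathbb E_{Q_q}g^2\le1+h^2\Big(\sum_j\sigma_{q,j}v_j^2\Big)^2 .$$

The gain is of order $h$, whereas the cost is of order $h^2$. A product of such tests over many short intervals therefore detects the class $p$. These tests are unknown, and the algorithm has to learn a substitute for their product.

## 3 Theoretical results

### 3.1 Poisson mixtures

**Theorem 3.** *There are a universal constant $C$ and an algorithm with the following property. Assume that*
$$H^2(\lambda_a,\lambda_b)\ge C\log(1/\alpha)\quad\text{for all }a\ne b,\qquad\varepsilon\le\alpha^C .$$
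*The algorithm runs in time $(d/\alpha)^{O(1)}$. With probability at least $1-\alpha$ it returns exactly $k$ codepoints, which satisfy $H^2(\hat\lambda_a,\lambda_a)\le\alpha$ up to relabeling.*

*On this event, assign $x$ to the codepoint that it prefers to all others, if there is one. A draw from component $a$ then fails to be assigned to $\hat\lambda_a$ with probability at most $\sum_{b\ne a}e^{-H^2(\lambda_a,\lambda_b)/50}$.*

The proof is in Section 6.4. Nothing is assumed about the size of the intensities, their ratios, or the linear independence of the means.

The separation is optimal up to the constant. Indeed, take $d=k=1/\alpha$, equal weights, and $\lambda_{a,j}=\tau(1+\mathbb 1_{j=a})$. All distances $H^2$ are of order $\tau$, and all Kullback–Leibler divergences equal $\tau\log2$. For $\tau=c\log k$, Fano's inequality shows that even the Bayes classifier errs with probability at least $1-c-o(1)$.

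Contamination of level $\alpha$ can imitate an additional component, so $\varepsilon<\alpha$ is necessary. This is the confusion between small clusters and noise described in [5]. We do not know whether $\varepsilon\le c\alpha$ suffices in Theorem 3. It does suffice at a larger separation, which is still free of the dimension.

**Theorem 4.** *There is a universal constant $C$ such that the following holds if $H^2(\lambda_a,\lambda_b)\ge\alpha^{-C}$ for all $a\neq b$ and $\varepsilon\le\alpha/C$. In time $(d/\alpha)^{O(1)}$, with probability at least $1-\alpha$, one can construct $k$ disjoint sets $G_a$, with polynomial-time membership tests, such that $\mathrm{Poi}(\lambda_a)(G_a)\ge1-\alpha^{10}$.*

### 3.2 Other exponential families

**Theorem 5.** *There is a universal constant $C$ such that the following holds. Consider a mixture with weights at least $\alpha$, observed with contamination at most $\alpha^C$, in one of two settings.*

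*(i) An observation consists of $N$ independent words drawn from a distribution $\pi_a$ on $d$ words, and $N\,H^2(\pi_a,\pi_b)\ge C\log(1/\alpha)$ for $a\ne b$.*

*(ii) The components are at Bhattacharyya distance at least $C\log(1/\alpha)$ from one another and have $d$ independent coordinates. For a known $R\ge 2$, each coordinate follows one of these families:*

- *Poisson;*
- *binomial, with a known number of trials at least $C\log(d/\alpha)$;*
- *Gaussian, with variance one and mean in $[-R,R]$;*
- *Gamma, with known shape $\kappa\le R$ and scale in $[1/R,R]$;*
- *negative binomial, with mass proportional to $\Gamma(\kappa+x)\theta^x/x!$, known $\kappa\le R$ and $\theta\le1-1/R$.*

*Then, with probability at least $1-\alpha$, one can find $k$ and a randomized classifier whose error on each component is at most $\alpha^{10}$. The running time is polynomial in $d$, $1/\alpha$ and, in case (ii), $R$.*

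The proof is in Section 6.5. Case (i) is nonparametric. Without separation, identifying such a mixture can require $2k-1$ words per observation [23]. In case (ii), the family may change with the coordinate, and $R$ affects only the computational cost and sample size. Some condition on the number of binomial trials is needed: the uniform law on $\{0,1\}^d$ is a mixture of two product laws with disjoint supports in $d$ different ways.

## 4 Description of the algorithm

From now on $\alpha$ is below a small universal constant $\alpha_0$. Replacing $\alpha$ by $\min(\alpha,\alpha_0)$ only changes the constants in Section 3. Since $\varepsilon$ is an upper bound, we may take it to be either $\alpha/1000$ or the smaller quantity, polynomial in $\alpha$, specified in Section 6.4.

Each subroutine uses fresh observations and has a failure probability $\beta$, at a cost polynomial in $1/\beta$. We take $\beta$ small enough for a union bound over all calls to give $\alpha^2$, and we work on the event that all calls succeed.

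### 4.1 Localization

A *$D$-cover* is a list of at most $\alpha^{-3}$ codepoints such that every $\lambda_a$ satisfies $H^2(\lambda_a,\nu)\le D$ for some $\nu$ in the list.

**Algorithm 1** (Localization). The input is a $D$-cover.

1. Join two codepoints if $H^2<100D$. For each connected component $\mathcal K$, let $G_{\mathcal K}$ be the set of $x$ that prefer some $\nu\in\mathcal K$ to every codepoint outside $\mathcal K$.
2. Draw $x_1,\dots,x_m$, with $m$ a large polynomial in $d$, $1/\varepsilon$ and $1/\beta$. The sets $G_{\mathcal K}$ containing at least $\alpha m/2$ of these points are called *cells*.
3. For each cell $G=G_{\mathcal K}$, fix $\nu^0\in\mathcal K$. Give the points of $G$ weights $\omega_i\in[0,1]$ with $\sum(1-\omega_i)\le3\varepsilon m$, and put $\bar x(\omega)=m^{-1}\sum\omega_ix_i$. Choose $\omega$ to minimize $\|(\bar x(\omega)-4\nu^0)_+\|_1$. Return $\nu_G=\nu^0+(\bar x(\omega)-4\nu^0)_+$.

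**Proposition 6.** *Let $D\ge1/\alpha$. The cells are disjoint and there are at most $2/\alpha$ of them. Each component $a$ can be attached to a cell $G$ with $\mathrm{Poi}(\lambda_a)(G)\ge1-\alpha^{-3}e^{-D}\geq 1-\varepsilon$, and each cell receives a component. Moreover, setting some coordinates of $\lambda_a$ to zero gives a vector $\tilde\lambda_a$ with*
$$\|\lambda_a-\tilde\lambda_a\|_1\le128\varepsilon/\alpha,\qquad\tilde\lambda_a\le(64/\alpha)\nu_G,\qquad H^2(\tilde\lambda_a,\nu_G)\le\alpha^{-7}D .$$

Section 6.2 iterates this step until $D$ no longer depends on $d$. Inside a cell we then face a mixture for which a positive vector $\nu$ is known such that, with $L=\alpha^{-21}$,
$$\lambda_a\le L\nu,\qquad\sum_j(\lambda_{a,j}-\nu_j)^2/\nu_j\le L\qquad\text{for all }a.\tag{2}$$

### 4.2 A trimmed recursion

Assume (2), and set
$$T=\lceil\log(1/\alpha)\rceil,\quad r=\lfloor\alpha^{-2}\rfloor,\quad n=T\lceil L^5\rceil,\quad\eta=\frac1{9n},\quad B=(3n)^4\alpha^{-240},\quad\xi=B^{-2}.$$
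Fix $s\le1/(2T)$, and cut the time axis of a pair into *blocks* of length $h=sT/n\le 1/n$. Index the signed types by $i=(j,\pm)$, and put $\nu_i=\nu_j$. The feature vector $\zeta\in\mathbb R^{1+2d}$ of a block has coordinates
$$\zeta_0=1,\qquad\zeta_i=(N_i-h\nu_i)/\sqrt{h\nu_i}.$$
A matrix on $\mathbb R^r\otimes\mathbb R^{1+2d}$ is viewed as an array of $r\times r$ submatrices indexed by these coordinates. We write $[\,\cdot\,]_+$ for the Frobenius projection onto the symmetric positive semidefinite matrices.

**Algorithm 2** (Trimmed recursion). Let $\psi_0$ be a fixed unit vector of $\mathbb R^r$. For $0\le t<n$, given a function $\psi_t$ of $t$ blocks, let $z=\psi_t\otimes\zeta$, where $\zeta$ comes from block $t+1$.

1. Estimate the following matrices to Frobenius accuracy $\xi$, by robust mean estimation:
   - $M=\mathbb E[zz'^\top]$, where $z$ and $z'$ use disjoint blocks of one unshuffled pair;
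   - $\Gamma=\mathbb E[\psi_t\psi_t^\top\otimes\zeta\zeta'^\top]$, where $\psi_t$, $\zeta$ and $\zeta'$ use disjoint blocks of one shuffled pair.

   The expectations refer to the uncontaminated mixture. Symmetrize $\hat M$.
2. Let $\hat\Theta_0=0$ and $\hat\Theta_i=[\hat\Gamma_{00}+\hat\Gamma_{0i}/\sqrt{h\nu_i}\,]_+$ for $i\neq0$. Put $\hat\Sigma=[\hat\Gamma]_++\mathrm{diag}(\hat\Theta_i)+3\eta I$.
3. Let $\mathcal M$ be spanned by the eigenvectors of the $r$ largest eigenvalues of $\hat M$. Let the rows of $A$ form a basis of $\hat\Sigma^{-1}\mathcal M$ with $A\hat\Sigma A^\top=I_r$.
4. Set $\psi_{t+1}=Az\,\mathbb 1\{\|Az\|^2\le B\}$.

**Proposition 7.** *Assume (2), and let the contamination be at most $B^{-7}$. Algorithm 2 runs in polynomial time. Its output satisfies $\|\psi_n\|^2\le B$ and, for every class $p$ with $8\le s\Delta_p\le16$,*
$$\mathbb E_{Q_p}\|\psi_n\|^2\le2\alpha^{-4},\qquad\|\mathbb E_{P_p}\psi_n\|\ge e^{5T}.$$

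### 4.3 From a large mean to a powerful test

The large mean in Proposition 7 may come from a rare event, so thresholding $\|\psi_n\|$ does not give a reliable test. We extract instead a test on a single interval of length $s$, which can then be repeated. This is a hybrid argument [24], run with averages over pools of samples.

**Algorithm 3** (Slicing). The input is a function $f$ on $\mathcal X^T$, an integer $\Lambda\geq1$, and samples from two laws $P,Q$ on $\mathcal X$. Let $K=4\Lambda^2$.

1. Choose a position $t$ and a set $U$ of other positions, uniformly at random.
2. Draw a pool of $K$ points from $Q$ for each position in $U$, and one point from $P$ for each remaining position other than $t$.
3. Place $x$ in position $t$. Let $g(x)$ be the root mean square of $f$ over the $K^{|U|}$ ways of choosing one point from each pool.
4. Draw $x_0\sim P$ and return $E=\{x:g(x)\ge g(x_0)\}$.

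**Proposition 8.** *Let $\ell=dP/dQ$ satisfy $\|(\ell-\Lambda)_+\|_{L^2(Q)}\le1$. Suppose that $0\le f\le F$, $\|f\|_{L^2(Q^T)}\le1$ and $\int f\,dP^T\ge2\cdot6^T$. Then $P(E)-Q(E)\ge1/(8\Lambda)$ with probability at least $(4\Lambda TF2^T)^{-1}$.*

Repeating Algorithm 3 yields a test of whether two observations share a component (Section 6.3). Clustering a few representatives with this test gives $k$ and the codepoints (Section 6.4). Propositions 6, 7 and 8 are proved in Section 7.

## 5 Proofs for Section 2

### 5.1 Proof of Lemma 1

Write $H=H(\nu,\nu')$, let $Z$ be the test statistic, and let $u_j\in[-1,1]$ be its coefficients. For $\lambda=\nu$ we have $\mathbb EZ=H^2/2$. In general put $e=\sqrt\lambda-\sqrt\nu$. Since $|u_j|\sqrt{\nu_j}\le|\sqrt{\nu_j}-\sqrt{\nu'_j}|$,
$$|\langle u,\lambda-\nu\rangle|\le2H\|e\|+\|e\|^2\le0.21H^2,\qquad\operatorname{Var}Z\le(H+\|e\|)^2\le1.21H^2 .$$
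Thus $\mathbb EZ\ge0.29H^2$. Bernstein's inequality for Poisson sums gives
$$\mathbb P(Z\le0)\le\exp\Big(-\frac{0.29^2H^2}{2(1.21+0.29/3)}\Big)\le e^{-H^2/40}.\qquad\square$$

### 5.2 Proof of Lemma 2

Under $P_p$, the counts $N^\pm_j$ have means $h\sigma_{p,j}(1\pm v_j)$. The first claim follows from $(1+v)^{3/2}+(1-v)^{3/2}-2\ge\frac34v^2$.

Let $W=\sum_j\sigma_{q,j}(2-\sqrt{1+v_j}-\sqrt{1-v_j})$. Under $Q_q$, the mean of $g$ is $1-hW$. Its variance is
$$h\sum_j\sigma_{q,j}\big[(\sqrt{1+v_j}-1)^2+(\sqrt{1-v_j}-1)^2\big]=2hW .$$
Hence $\mathbb E_{Q_q}g^2=1+h^2W^2$. Finally,
$$0\le2-\sqrt{1+v}-\sqrt{1-v}\le v^2\qquad(|v|\le1).\tag{3}$$
$\square$

## 6 Proofs for Section 3

### 6.1 Intermediate results

We use two published results about a law $S$ on $\mathbb R^{d'}$ with covariance at most $\varsigma^2I$. In both, the sample size and running time are polynomial in $d'$, $1/\gamma$ and $\log(1/\beta)$. The dependence on $\beta$ follows from the usual repetition argument.

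**(RM)** *Robust mean estimation* [10]. Let $\gamma\le c$. From samples of any law within total variation $\gamma$ of $S$, one can estimate the mean of $S$ to within $C\varsigma\sqrt\gamma$.

**(LD)** *List decoding* [6, 12]. From samples of any law $S'\ge\gamma S$, one can compute $O(1/\gamma)$ points, one of which is within $C\varsigma\gamma^{-1/2}\log(2/\gamma)$ of the mean of $S$.

The next lemma converts their Euclidean guarantees into bounds on $H$.

**Lemma 9.** *If $\hat\lambda,\lambda\ge0$ vanish where $\nu$ does, and $\sum_j(\hat\lambda_j-\lambda_j)^2/\nu_j\le\rho^2$, then*
$$H^2(\hat\lambda,\lambda)\le4\rho^2+2\rho H(\lambda,\nu).$$

*Proof.* Coordinates with $\lambda_j\ge\nu_j/4$ contribute at most $\sum(\hat\lambda_j-\lambda_j)^2/\lambda_j\le4\rho^2$. The other coordinates have total $\nu$-mass at most $4H^2(\lambda,\nu)$. They contribute at most $\sum|\hat\lambda_j-\lambda_j|\le2\rho H(\lambda,\nu)$, by Cauchy–Schwarz. $\square$

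### 6.2 Proof of Theorem 4

We first build a cover whose accuracy does not depend on $d$. This uses no separation, and holds for both of our choices of $\varepsilon$.

A draw $X\sim\mathrm{Poi}(\lambda)$ satisfies $\mathbb EH^2(X,\lambda)\le d$. Each observation is thus within $H^2\le4d$ of a given $\lambda_a$ with probability at least $3\alpha/4-\varepsilon\ge\alpha/2$. So $\lceil\alpha^{-2}\rceil$ observations form a $D_0$-cover, with $D_0=4d\alpha^{-12}$, except with probability $ke^{-1/(2\alpha)}$.

Given a $D$-cover, run Algorithm 1. For each cell $G$, apply (LD) with $\gamma=\alpha/2$ to $X/\sqrt{\nu_G}$, where $X\sim\Pi'$ and the coordinates where $\nu_G$ vanishes are dropped. Multiply the outputs by $\sqrt{\nu_G}$ and take positive parts. This gives $O(\alpha^{-2})\le\alpha^{-3}$ codepoints in all.

Let $a$ be attached to $G$. Since $\tilde\lambda_a$ is obtained by zeroing coordinates of total intensity at most $0.128$, we have $\Pi\ge\frac34\alpha\,\mathrm{Poi}(\tilde\lambda_a)$. Therefore $\Pi'\ge\frac\alpha2S$ for some law $S\le2\,\mathrm{Poi}(\tilde\lambda_a)$. Under $S$, the vector $(X-\tilde\lambda_a)/\sqrt{\nu_G}$ has second moment matrix at most $(128/\alpha)I$. So some output $\hat\lambda$ satisfies the hypothesis of Lemma 9 for $\tilde\lambda_a$, with $\rho^2=\alpha^{-3}$. As $H(\tilde\lambda_a,\lambda_a)\le1$,
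$$H^2(\hat\lambda,\lambda_a)\le2+8\alpha^{-3}+4\alpha^{-5}\sqrt D\le\alpha^{-6}\sqrt D .$$
After $i$ rounds the accuracy is $\alpha^{-12}(4d)^{2^{-i}}$. After $\lceil\log_2\log_2(4d)\rceil$ rounds it is at most $2\alpha^{-12}$. A last run of Algorithm 1 gives cells with
$$H^2(\tilde\lambda_a,\nu_G)\le2\alpha^{-19}.\tag{4}$$
Two components attached to the same cell are then at distance $H<\alpha^{-10}$. Under the separation of Theorem 4, each cell therefore has exactly one component, and Proposition 6 concludes. $\square$

### 6.3 Testing whether two observations share a component

**Lemma 10.** *Assume (2), contamination at most $B^{-7}$, and $H^2(\lambda_a,\lambda_b)\ge C\log(1/\alpha)$ for $a\ne b$, with $C$ large enough. In polynomial time one can construct a randomized test that decides whether $a=b$, with error at most $\alpha^{100}$ under every $P_{(a,b)}$.*

*Proof.* Let $\Lambda=\lceil e^{112}\rceil$, $K=4\Lambda^2$ and $N=\lceil C_1\log(1/\alpha)\rceil$. Choose $C_1$ so that
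$$N\ge KT+1,\qquad B^3e^{-N/(512\Lambda^2)}\le\alpha^{100}.$$
This is possible because $B$ is polynomial in $1/\alpha$ and does not depend on $N$. Take $C$ so large that $\Delta_p\ge8N$ whenever $a\ne b$. By (2), $H^2(\lambda_a,\nu)\le L$, so $\Delta_p\le4L$. Every class with $a\ne b$ therefore has $8\le s\Delta_p\le16$ for one of the scales $s=2^{-i}/N$, $0\le i\le\log_2L$.

For each scale, run Algorithm 2. A *view* is a run of $n/T$ consecutive blocks, so it has length $s$. Then $f=\alpha^2\|\psi_n\|/\sqrt2$ is a function of $T$ views.

Fix a class $p$ with $8\le s\Delta_p\le16$, and let $P,Q$ be the laws of a view under $P_p,Q_p$. By (1),
$$\|(\ell-\Lambda)_+\|_{L^2(Q)}\le\|\ell^2\|_{L^2(Q)}/\Lambda\le1 .$$
By Proposition 7, we have $f\le\sqrt B$, $\|f\|_{L^2(Q^T)}\le1$ and $\int f\,dP^T\ge e^{3T}/\sqrt2\ge2\cdot6^T$. So Proposition 8 applies.

Run Algorithm 3 on a single observed pair, using disjoint views as samples from $P$ and further shuffled views as samples from $Q$. At most $KT+1\le1/s$ views are needed. The output satisfies $P(E)-Q(E)\ge1/(8\Lambda)$ with probability at least
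$$\alpha^2\big(4\Lambda T\sqrt B\,2^T\big)^{-1}-2B^{-7}\ge1/B .$$
Here $\alpha^2$ bounds the probability of class $p$ from below, and $2B^{-7}$ accounts for contamination. Repeat this $\lceil B^2\rceil$ times per scale. We obtain at most $B^3$ sets, which include a successful one for every class with $a\ne b$, except with probability $\alpha^{-2}e^{-B}$. Membership in each set takes $K^T=\alpha^{-O(1)}$ evaluations of $f$.

To test a new pair, take for each set $E$ a sequence of $N$ disjoint views at its scale. Average the differences $\mathbb 1_E(\text{view})-\mathbb 1_E(\text{shuffled view})$. Declare $a\ne b$ if some average is at least $1/(16\Lambda)$.

Given the class, the differences for one set are independent and lie in $[-1,1]$. Their mean is zero if $a=b$, and at least $1/(8\Lambda)$ for some set if $a\ne b$. Hoeffding's inequality and a union bound finish the proof. $\square$

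### 6.4 Proof of Theorem 3

Take $\varepsilon=\alpha B^{-7}/200$, which exceeds $\alpha^C$ for a universal $C$. Compute cells as in Section 6.2, and fix a cell $G$. Rejection sampling gives access to $\Pi'(\cdot\mid G)$.

Let $\mu=\sum w_a\mathrm{Poi}(\lambda_a)$, the sum being over the components attached to $G$. Then $\|\Pi'\mathbb 1_G-\mu\|_1\le3\varepsilon$, and $\mu$ has mass at least $\alpha$. Hence $\Pi'(\cdot\mid G)$ is within total variation $131\varepsilon/\alpha\le B^{-7}$ of a mixture of the laws $\mathrm{Poi}(\tilde\lambda_a)$, with weights at least $\alpha$. Drop the coordinates where $\nu=\nu_G$ vanishes. By Proposition 6 and (4), we have $\tilde\lambda_a\le L\nu$ and
$$\sum_j(\tilde\lambda_{a,j}-\nu_j)^2/\nu_j\le(1+8/\sqrt\alpha)^2H^2(\tilde\lambda_a,\nu)\le L .$$
So (2) holds. Also $H(\tilde\lambda_a,\tilde\lambda_b)\ge H(\lambda_a,\lambda_b)-2$, so Lemma 10 applies.

Draw $\lceil\alpha^{-2}\rceil$ points from the cell, and couple them with labeled draws from the mixture. Except with probability $\alpha^{10}$, the following all hold:

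- the coupling succeeds for every point;
- every component of the cell appears;
- all pairwise tests are correct;
- conditionally on any one of the points, its test against a fresh draw from any component of the cell errs with probability at most $\alpha^{50}$.

The last item follows from Markov's inequality. The pairwise tests thus reveal the number of components in the cell and give one representative of each.

Keep the fresh points of the cell that are declared to share a component with the representative of $a$. Their law is within total variation $\alpha^{47}$ of $\mathrm{Poi}(\tilde\lambda_a)$. Apply (RM) to $X/\sqrt\nu$, whose covariance under $\mathrm{Poi}(\tilde\lambda_a)$ is at most $LI$. Rescaling and taking positive parts gives $\hat\lambda_a$ as in Lemma 9, with $\rho^2\le CL\alpha^{47}$. Hence $H^2(\hat\lambda_a,\tilde\lambda_a)\le C\alpha^{5/2}$, and $H^2(\hat\lambda_a,\lambda_a)\le\alpha$.

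There are at most $2/\alpha$ cells, so the total failure probability is at most $\alpha$. The classification bound follows from Lemma 1, because $H(\hat\lambda_a,\hat\lambda_b)\ge H(\lambda_a,\lambda_b)-2\sqrt\alpha$. $\square$

### 6.5 Proof of Theorem 5

We apply to each observation a randomized map that does not depend on the unknown parameters. It sends each component to within total variation $\alpha^{C'}$ of a product Poisson law, where $C'$ can be made as large as needed. Such a map does not increase the contamination. It remains to check that the separation is preserved up to a constant factor, and to apply Theorem 3.

*Words.* Draw $N'\sim\mathrm{Poi}(N/2)$ and keep $\min(N',N)$ of the words at random. The counts are within total variation $e^{-cN}$ of $\mathrm{Poi}(N\pi_a/2)$. These intensities are at distance $H^2=NH^2(\pi_a,\pi_b)/2$. Since $H^2(\pi_a,\pi_b)\le2$, the hypothesis forces $N\ge\frac C2\log(1/\alpha)$ when $k\geq2$. To cover $k=1$, return a single cluster whenever this inequality fails.

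In case (ii), both $\delta$ and $H^2$ are additive over coordinates, so we treat one coordinate at a time.

*Binomial.* This is the previous case with two words. If $\varrho$ is the Hellinger affinity of one trial under two parameters, then $H^2=N(1-\varrho)$ and $\delta=-N\log\varrho$. Either $\varrho\ge1/2$ and $H^2\ge\delta/2$, or $H^2\ge N/2$. In the second case this coordinate alone provides the required separation.

*Gaussian.* Take $N\ge\max(R^2,C\log(d/\alpha))$ and independent standard Gaussians $Z_1,\dots,Z_N$, with average $\bar Z$. The variables $X/\sqrt N+Z_i-\bar Z$ are independent with law $\mathcal N(\mu/\sqrt N,1)$. The number of positive ones is binomial, and its success probability has derivative at least $c/\sqrt N$ in $\mu$. The binomial construction thus gives $H^2\ge c(\mu-\mu')^2=8c\,\delta$.

*Gamma.* A Gamma variable $X$ of scale $b$ is the sum of the points of a Poisson process with intensity $\kappa u^{-1}e^{-u/b}\,du$. The points divided by $X$ are independent of $X$ and follow the Poisson–Dirichlet law with parameter $\kappa$ [18]. Generate them by stick-breaking, and count those in each interval $[2^i,2^{i+1})$ with $1/R\le2^i\le2R$. Capping the number of breaks at a suitable polynomial has a negligible effect.

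Let $t=b/b'<1$. At least $(1+\log_2(1/t))/2$ of the intervals satisfy $b\le2^i\le2b'$. On each of them, the intensity under $b'$ is at least $c\kappa$, and the intensity under $b$ is smaller by a factor at least $e^{1-t}$. Therefore
$$H^2\ge c\kappa(1-t)^2(1+\log(1/t))\ge c'\kappa\log\frac{1+t}{2\sqrt t}=c'\delta .$$

*Negative binomial.* We may write $X=\sum_{i\ge1}iN_i$, with independent $N_i\sim\mathrm{Poi}(\kappa\theta^i/i)$. Given $X$, the sequence $(N_i)$ is an Ewens partition of $X$ with parameter $\kappa$. Its law does not depend on $\theta$, and it can be sampled. By sufficiency, the full sequence has $H^2=2\delta$. Keeping the indices $i\le CR\log(Rd)$ loses at most $1/d$ in $H^2$. Capping $X$ at a suitable polynomial has a negligible effect. $\square$

## 7 Technical proofs for Section 4

### 7.1 Proof of Proposition 6

Preference is antisymmetric, so the sets $G_{\mathcal K}$ are disjoint. For each $a$, fix a codepoint within $H^2\le D$ of $\lambda_a$, and attach $a$ to its connected component $\mathcal K$. Lemma 1 and a union bound give the stated bound on $\mathrm{Poi}(\lambda_a)(G_{\mathcal K})$. Moreover,
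$$H(\lambda_a,\nu^0)\le\rho:=11\alpha^{-3}\sqrt D .$$

Couple the sample with a labeled *clean* sample from $\Pi$. Call an index *dirty* if the two points differ, or if the clean point falls outside the set attached to its label. For $J\subset\{1,\dots,d\}$, write $Y_J=\sum_{j\in J}X_j$. For $m$ large enough, the following hold with probability $1-\beta$.

- At most $3\varepsilon m$ indices are dirty, and each label $a$ occurs $m_a\ge0.9\alpha m$ times.
- The mean $\bar x_a$ of the clean points with label $a$ satisfies $H(\bar x_a,\lambda_a)\le1$.
- For every $a$ and $J$, put $I=\sum_{j\in J}\lambda_{a,j}$ and $\tau=4(1+I)$. The mean of $\min(Y_J,\tau)$ over the clean points with label $a$ is within $\tau\varepsilon/\alpha$ of its expectation.

The second item uses $\mathbb E[H^2(\bar x_a,\lambda_a)\mid m_a]\le d/m_a$. The third uses Hoeffding's inequality and a union bound over $k2^d$ choices. By the first item, the cells are exactly the sets with an attached component.

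*Proximity.* Giving weight one to the non-dirty points of $G$, and zero to the others, is feasible. Note that $(x-4y)_+\le4(\sqrt x-\sqrt y)^2$ for $x,y\ge0$. By monotonicity and convexity, the optimal value is at most
$$\max_{a\text{ attached to }G}\|(\bar x_a-4\nu^0)_+\|_1\le4(\rho+1)^2 .$$
Hence $H(\nu_G,\nu^0)\le2(\rho+1)$ and $H(\lambda_a,\nu_G)\le3\rho+2$.

*Domination.* By construction, $\nu_G\ge\bar x(\omega)/4$. Let $J=\{j:\lambda_{a,j}>(64/\alpha)\nu_{G,j}\}$, with $I$ and $\tau$ as above. Then
$$\sum_i\omega_iY_J(x_i)\le4m\sum_{j\in J}\nu_{G,j}\le\alpha mI/16\le m_aI/8 .$$
On the other hand, $\mathbb E(Y_J-\tau)_+\le\mathbb EY_J^2/(4\tau)=I/16$ under component $a$. The clean points with label $a$ lose total weight at most $6\varepsilon m\le12(\varepsilon/\alpha)m_a$, through dirt or trimming. So the left-hand side above is at least $m_a(15I/16-13\tau\varepsilon/\alpha)$.

Comparing the two bounds gives $I\le64(\varepsilon/\alpha)(1+I)$, hence $I\le128\varepsilon/\alpha$. Let $\tilde\lambda_a$ be $\lambda_a$ with the coordinates in $J$ set to zero. Then $H(\tilde\lambda_a,\nu_G)\le3\rho+3\le4\rho$, and $16\rho^2\le\alpha^{-7}D$. $\square$

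### 7.2 Proof of Proposition 7

Call $p$ a *target* if $8\le s\Delta_p\le16$. We prove by induction on $t$ that $\|\psi_t\|^2\le B$ and
$$\sum_qw_qS_q\preceq(1+1/n)I,\qquad\text{where }S_q=\mathbb E_{Q_q}\psi_t\psi_t^\top,\tag{5}$$
$$\|\mathbb E_{P_p}\psi_t\|\ge\big(1+(6T-4)/n\big)^t\qquad\text{for every target }p.\tag{6}$$
These hold at $t=0$. At $t=n$ they imply the proposition, since $r\le\alpha^{-2}$, $w_p\ge\alpha^2$, $T\ge10$ and $n\ge100T$. Assume that they hold at step $t$.

*Step 1: estimation.* By (2), under every $P_q$ and $Q_q$, the vector $\zeta$ has covariance at most $LI$ and a mean of squared norm at most $1+2hL$. So $\mathbb E\zeta\zeta^\top\preceq4LI$.

Disjoint blocks are independent given the class. Viewed as vectors, the random matrices that define $M$ and $\Gamma$ therefore have second moment matrices at most $(4BL)^2I$. Pairs have contamination at most $2B^{-7}$. By (RM), the accuracy is $CBL\cdot B^{-7/2}\le\xi$, as required.

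Put $m_q=\mathbb E_{P_q}z$ and $u_q=\mathbb E_{Q_q}\zeta$. Then
$$M=\sum_qw_qm_qm_q^\top,\qquad\Gamma=\sum_qw_qS_q\otimes u_qu_q^\top .$$
The second moment of $z$ on shuffled pairs is
$$\Sigma:=\sum_qw_q\mathbb E_{Q_q}zz^\top=\Gamma+\mathrm{diag}(\Theta_i).$$
Here $\Theta_0=0$ and, for $i=(j,\pm)$,
$$\Theta_i=\sum_qw_qS_q\,\frac{\sigma_{q,j}}{\nu_j}=\Gamma_{00}+\frac{\Gamma_{0i}}{\sqrt{h\nu_i}} .$$
Projections onto a convex set are contractions. Hence $\|[\hat\Gamma]_+-\Gamma\|_F\le\xi$ and
$$e_i:=\|\hat\Theta_i-\Theta_i\|_F\le\xi+\xi_i/\sqrt{h\nu_i},\qquad\text{with }\sum_i\xi_i^2\le\xi^2.\tag{7}$$

*Step 2: $\hat\Sigma$ dominates $\Sigma$ outside a rare event.* Let $J=\{i:e_i>\eta\}$. By (7), $\sum_{i\in J}h\nu_i\le4\xi^2/\eta^2$. Let $\mathcal E$ be the event that block $t+1$ contains a token with index in $J$. Under every $P_q$ and $Q_q$, its probability is at most $4L\xi^2/\eta^2$.

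Define $\zeta^\circ$ from $\zeta$ by replacing the counts indexed by $J$ with zero. Then $\zeta^\circ=\zeta$ outside $\mathcal E$. Under $Q_q$, the covariance of $\zeta^\circ$ is that of $\zeta$ with the entries in $J$ set to zero. Its mean $u_q^\circ$ satisfies $\|u_q^\circ-u_q\|\le2L\xi/\eta$, so that
$$\|u_q^\circ u_q^{\circ\top}-u_qu_q^\top\|\le6L^2\xi/\eta\le\eta/2 .$$
Using (5), and $e_i\le\eta$ for $i\notin J$, we get
$$\sum_qw_q\mathbb E_{Q_q}[zz^\top\mathbb 1_{\mathcal E^c}]\preceq\Gamma+\eta I+\mathrm{diag}(\Theta_i\mathbb 1_{i\notin J})\preceq\hat\Sigma.\tag{8}$$
Since $\|\psi_{t+1}\|^2\le B$ and $A\hat\Sigma A^\top=I$, it follows that
$$\sum_qw_q\mathbb E_{Q_q}\psi_{t+1}\psi_{t+1}^\top\preceq(1+4BL\xi^2/\eta^2)I\preceq(1+1/n)I .$$
This is (5) at step $t+1$.

*Step 3: one block increases the signal.* Fix a target $p$, with vector $v$, and let $g$ be the test of Lemma 2. By (2) and convexity, the coordinates with $\nu_j>2\sigma_{p,j}$ have total $\nu$-mass at most $4L$. Since also $\Delta_p\le4L$,
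$$\sum_j\nu_jv_j^2\le2\Delta_p+4L\le12L .$$
Lemma 2 now gives
$$\mathbb E_{P_p}g\ge1+6T/n,\qquad\mathbb E_{Q_q}g^2\le1+144L^4/n^2\le1+1/n\quad\text{for all }q.$$

Write $g=\langle\mathbf g,\zeta\rangle$. By (3), $1-12hL\le\mathbf g_0\le1$. For $i=(j,\pm)$ we have $|\mathbf g_i|\le\sqrt{h\nu_i}\,|v_j|$. So $\sum_{i\ne0}\mathbf g_i^2\le24hL\le1$, and (7) gives $\sum_{i\ne0}e_i\mathbf g_i^2\le2\xi$.

Let $\mathbf f$ be the unit vector in the direction of $\mathbb E_{P_p}\psi_t$, and put $y=\mathbf f\otimes\mathbf g$. Then $\|y\|^2\le2$, and by (5),
$$y^\top\Sigma y=\sum_qw_q(\mathbf f^\top S_q\mathbf f)\,\mathbb E_{Q_q}g^2\le(1+1/n)^2 .$$
Consequently $y^\top\hat\Sigma y\le y^\top\Sigma y+4\xi+6\eta\le(1+2/n)^2$. By Cauchy–Schwarz,
$$\|\hat\Sigma^{-1/2}m_p\|\ge\frac{\langle y,m_p\rangle}{1+2/n}\ge\Big(1+\frac{6T-3}n\Big)\|\mathbb E_{P_p}\psi_t\|.\tag{9}$$

*Step 4: compression.* The matrix $M$ is positive semidefinite with rank at most $r$. By Weyl's inequality, the $(r+1)$-th largest eigenvalue of $\hat M$ is at most $\xi$. For a unit vector $x\perp\mathcal M$, we thus have $w_p\langle x,m_p\rangle^2\le x^\top Mx\le2\xi$. So $m_p$ is within $\sqrt{2\xi}/\alpha$ of $\mathcal M$.

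The columns of $\hat\Sigma^{1/2}A^\top$ form an orthonormal basis of $\hat\Sigma^{-1/2}\mathcal M$. Hence $\|Am_p\|$ is the norm of the projection of $\hat\Sigma^{-1/2}m_p$ on this space. As $\hat\Sigma\succeq\eta I$,
$$\|Am_p\|\ge\|\hat\Sigma^{-1/2}m_p\|-\frac{\sqrt{2\xi/\eta}}\alpha\ge\|\hat\Sigma^{-1/2}m_p\|-\frac1{3n}.\tag{10}$$

*Step 5: trimming.* We bound $\mathbb E_{P_p}[\|Az\|\mathbb 1\{\|Az\|^2>B\}]$. Since $\|A\|^2\le1/\eta$, we have $\mathbb E_{P_p}\|Az\|^2\le4rBL/\eta$. By Cauchy–Schwarz, the contribution of $\mathcal E$ is at most
$$(16rBL^2\xi^2/\eta^3)^{1/2}\le1/(3n).$$
For the rest, let $Z=\|Az\|\mathbb 1_{\mathcal E^c}$. By (8), $\mathbb E_{Q_p}Z^2\le r/w_p\le\alpha^{-4}$. By (1), the likelihood ratio of the first $t+1$ blocks has $L^4(Q_p)$ norm at most $e^{56T}\le\alpha^{-57}$. Hölder's inequality with exponents $4,2,4$, followed by Markov's inequality, gives
$$\mathbb E_{P_p}[Z\mathbb 1\{Z^2>B\}]\le\alpha^{-57}\,\alpha^{-2}\,(\alpha^{-4}/B)^{1/4}=\frac1{3n}.$$
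Together with (9) and (10), these bounds yield
$$\|\mathbb E_{P_p}\psi_{t+1}\|\ge\Big(1+\frac{6T-3}n\Big)\|\mathbb E_{P_p}\psi_t\|-\frac1n .$$
Since $\|\mathbb E_{P_p}\psi_t\|\ge1$, this proves (6) at step $t+1$. There are $n=\alpha^{-O(1)}$ steps, each involving matrices of order $r(1+2d)$, so the running time is polynomial. $\square$

### 7.3 Proof of Proposition 8

Let $\ell'=\min(\ell,\Lambda)$ and $\ell''=(\ell-\Lambda)_+$. For a bounded function $g\ge0$ on $\mathcal X$, define
$$\mathcal N(g)=\mathbb E\Big(\frac1K\sum_{i=1}^Kg(y_i)^2\Big)^{1/2},\qquad y_1,\dots,y_K\text{ independent with law }Q .$$
Call $g$ *useful* if $P(g>u)-Q(g>u)\ge1/(4\Lambda)$ for some $u\ge0$.

*Step 1.* We claim that if $g$ is not useful, then
$$\mathbb E_Q[\ell'g]\le3\mathcal N(g).\tag{11}$$
This is clear if $\mathcal N(g)=0$. Otherwise let $u=4\Lambda\mathcal N(g)$. Since $\mathbb E\max_ig(y_i)\le2\Lambda\mathcal N(g)$, Markov's inequality gives $Q(g\le u)^K\ge1/2$. Considering the disjoint events on which exactly one $g(y_i)$ exceeds $u$, we get
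$$2\Lambda\mathcal N(g)\ge\mathbb E\max_ig(y_i)\ge\frac K2\,\mathbb E_Q[g\mathbb 1_{g>u}].$$
Hence $\Lambda\,\mathbb E_Q(g-u)_+\le\mathcal N(g)$. As $g$ is not useful, integrating over its level sets gives
$$\mathbb E_P\min(g,u)\le\mathbb E_Qg+u/(4\Lambda)\le2\mathcal N(g).$$
Adding the last two bounds proves (11).

*Step 2.* Expand $P^T=(\ell'Q+\ell''Q)^{\otimes T}$ into $2^T$ terms. One of them gives $f$ an integral at least $2\cdot3^T$. Let $S$ be the set of positions where this term has the factor $\ell''Q$, and let $t_1,\dots,t_q$ be the other positions.

For $0\le i\le q$, define $a_i$ as follows. Take the root mean square of $f$ over pools at the positions $t_{i+1},\dots,t_q$, and take its expectation over these pools. Then integrate the positions $t_1,\dots,t_i$ against $\ell'Q$, and the positions in $S$ against $\ell''Q$.

By the choice of $S$, $a_q\ge2\cdot3^T$. By Jensen's inequality and Cauchy–Schwarz,
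$$a_0\le\|f\|_{L^2(Q^T)}\,\|\ell''\|_{L^2(Q)}^{|S|}\le1 .$$

Let $g$ be the function formed by Algorithm 3 for $t=t_i$ and $U=\{t_{i+1},\dots,t_q\}$. Then $a_i$ is the integral of $\mathbb E_Q[\ell'g]$ over the pools and fixed points that define $g$, and $a_{i-1}$ is the integral of $\mathcal N(g)$ against the same measure. Since $\ell'Q\le P$ and $\ell''Q\le P$, this measure is dominated by the law from which the algorithm samples.

Let $\pi$ be the maximum over $(t,U)$ of the probability that $g$ is useful. By (11) and $g\le F$, we have $a_i\le3a_{i-1}+F\pi$. Thus
$$2\cdot3^T\le a_q\le3^T(1+F\pi/2),$$
so $\pi\ge2/F$. The maximizing pair $(t,U)$ is drawn with probability at least $1/(T2^T)$.

*Step 3.* Suppose that $g$ is useful at level $u$. Let $u'$ be the smallest number with $P(u<g\le u')\ge1/(8\Lambda)$. With probability at least $1/(8\Lambda)$, we have $u<g(x_0)\le u'$. In that case $E\subset\{g>u\}$, and $P(E)\ge P(g>u)-1/(8\Lambda)$. Hence $P(E)-Q(E)\ge1/(8\Lambda)$. Multiplying the three probabilities gives the result. $\square$
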